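\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}

\def\h{\mathscr{H}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cl}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title[Integrability of graphs and lattices]
{On the Integrability of Graphs with Smallest Eigenvalue at Least $-3$,
and of Integral Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smallest eigenvalue, Hoffman graph, Integral lattice,
Sum of squares}
\subjclass[2020]{05C50, 11E25, 11H55}

\begin{document}

\begin{abstract}
Every graph with smallest eigenvalue at least $-2$ is $2$-integrable.
We show that no constant has this property at $-3$: for graphs with $n$
vertices, the scale that is needed lies between $cn$ and $Cn\log n$.
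At $-4$, no constant suffices even for graphs of large minimum valency.
The method behind the upper bound applies to all integral lattices.
It shows that an integral lattice of rank $n$ is $s$-integrable whenever
$s\ge Cn^2\log^2n$, and it lowers the bound in Mordell's Waring problem
for squares of linear forms from $e^{O(\sqrt n)}$ to $O(n^2\log^2n)$.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Cameron, Goethals, Seidel and Shult \cite{CGSS} proved that a connected
graph with smallest eigenvalue at least $-2$ is a generalized line graph
or is represented in the root system $E_8$. Much later work has looked
for a similar description below $-2$. Extending a theorem of Hoffman
\cite{Hoffman}, Woo and Neumaier \cite{WN} showed that the graphs with
smallest eigenvalue at least $-1-\sqrt2$ and large minimum valency are
$\h$-line graphs for a family $\h$ of four Hoffman graphs. Taniguchi
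\cite{T2} characterized one class of $\h$-line graphs by $38$ forbidden
subgraphs. The theory was carried to $-3$ in \cite{JKMT,KYY}, where the
description is given by integral coordinates with a bounded denominator.
See \cite{KCY} for a survey, and \cite{CKLY} for signed graphs.

In this paper we show that such a description cannot be carried further,
and we determine the denominator needed at $-3$ up to a logarithmic
factor.

\begin{df}
The \emph{norm} of a vector $x$ in a Euclidean space is $|x|^2=(x,x)$.
A lattice $L$ is \emph{integral} if $(x,y)\in\Z$ for all $x,y\in L$.
An \emph{embedding} of lattices is a homomorphism preserving inner
products. Following Conway and Sloane \cite{CS}, for a positive integer
$s$ we call $L$ \emph{$s$-integrable} if $\sqrt s\,L$ embeds in $\Z^m$
for some $m$.
\end{df}

\begin{df}
Let $\Gamma$ be a graph with adjacency matrix $A$ and smallest eigenvalue
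$\lambda_{\min}(\Gamma)$, and put $t=\lceil-\lambda_{\min}(\Gamma)\rceil$.
We call $\Gamma$ \emph{$s$-integrable} if
\[
 s(A+tI)=N^TN
\]
for some integer matrix $N$. Equivalently, the lattice generated by
vectors with Gram matrix $A+tI$ is $s$-integrable.
\end{df}

This notion covers the line graph constructions. Let $\h$ be a finite
family of Hoffman graphs with smallest eigenvalue at least $-t$. For a
slim $\h$-line graph, $A+tI$ is a principal submatrix of $CC^T+S$. Here
$C$ is the incidence matrix of slim and fat vertices in a cover graph,
and $S$ is block diagonal, with blocks from a finite list of positive
semidefinite integer matrices. Hence one value of $s$ serves for all slim
$\h$-line graphs. The following is known.

\begin{thm}[\cite{CGSS,KYY}]\label{thm:known}
\leavevmode
\begin{enumerate}[{\rm (i)}]
\item Every graph with smallest eigenvalue at least $-2$ is
$2$-integrable.
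\item Every connected graph with smallest eigenvalue at least $-3$ and
sufficiently large minimum valency is $2$-integrable.
\end{enumerate}
\end{thm}

The complement of the McLaughlin graph has smallest eigenvalue $-3$ and is
not $2$-integrable \cite{KRY}. Thus the work of Koolen, Yang and Yang
\cite{KYY} leads to two questions. Does (i) hold at $-3$ with a larger
constant in place of $2$? Does (ii) hold at $-4$ with a larger constant?
Our main result answers the first question negatively, with nearly
matching bounds.

\begin{thm}\label{thm:main}
Let $s_0$, $t$ and $n$ be positive integers.
\begin{enumerate}[{\rm (i)}]
\item There is a connected graph with at most $5\cdot10^6s_0$ vertices and
smallest eigenvalue in $(-3,-2)$ which is not $s$-integrable for any
$s\le s_0$.
\item A graph with $n$ vertices and smallest eigenvalue at least $-t$ is
$s$-integrable for every integer $s\ge200\,tn\log_2(2tn)$.
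\end{enumerate}
\end{thm}

Let $\sigma(n)$ be the least $s$ such that all graphs with at most $n$
vertices and smallest eigenvalue at least $-3$ are $s$-integrable. Then
\[
 2\cdot10^{-7}\,n<\sigma(n)\le\lceil600\,n\log_2(6n)\rceil .
\]
Each graph in (i) is the intersection graph of a system of triples with
one pendant vertex added. So it is a single vertex away from being a slim
$\h$-line graph, where $\h$ consists of one slim vertex with three fat
neighbours. The second question also has a negative answer.

\begin{thm}\label{thm:valency}
Let $t\ge4$, $s_0$ and $\delta$ be positive integers. There is a connected
graph with smallest eigenvalue in $(-t,-t+1)$ and minimum valency at least
$\delta$ which is not $s$-integrable for any $s\le s_0$.
\end{thm}

The proof of Theorem~\ref{thm:main}(ii) applies to two older problems.
Let $\phi(s)$ be the least rank of an integral lattice which is not
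$s$-integrable. Conway and Sloane \cite{CS} proved that $\phi(s)=O(s)$,
and gave a lower bound of order $\log\log s/\log\log\log s$.

Next, let $g(n)$ be the least integer such that every sum of squares of
integral linear forms in $n$ variables is a sum of $g(n)$ such squares.
This analogue of Waring's problem goes back to Mordell \cite{Mordell} and
Ko \cite{Ko}. Explicit bounds were given by Icaza \cite{Icaza} and by Kim
and Oh \cite{KO}. The best bound known to us is $g(n)\le e^{O(\sqrt n)}$,
due to Beli, Chan, Icaza and Liu \cite{BCIL}, whose method also gives a
lower bound of order $\log^2s$ for $\phi(s)$. We show that both functions
have polynomial growth.

\begin{thm}\label{thm:lattice}
There is an absolute constant $C$ such that the following hold for all
$n\ge2$.
\begin{enumerate}[{\rm (i)}]
\item An integral lattice of rank at most $n$ is $s$-integrable for every
integer $s\ge Cn^2\log^2n$. In particular,
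$\phi(s)=\Omega(\sqrt s/\log s)$.
\item $g(n)\le Cn^2\log^2n$.
\end{enumerate}
\end{thm}

We have not optimized the constants. We do not know whether the logarithm
in the upper bound for $\sigma(n)$ is needed, and the exact exponents for
$\phi$ and $g$ remain open.

\section{NON-INTEGRABLE GRAPHS BUILT FROM ADDITION CHAINS}

Throughout this section, $\ell>48$ is an integer and $q=2^\ell$. Our goal
is Proposition~\ref{prop:lower}. We write $\|\theta\|$ for the distance
from a real number $\theta$ to the nearest integer.

For an integer $a$ with $2^h\le a<2^{h+1}$, put
$a_j=\lfloor a/2^{h-j}\rfloor$ for $0\le j\le h$. Thus
\[
 a_0=1,\qquad a_{j+1}=2a_j+\delta_j\quad(\delta_j\in\{0,1\}),
 \qquad a_h=a .
\]
For an integer $k$, define
\[
 E_a(k)=\sum_{j=0}^h\|a_jk/q\|^2 .
\]
The digit counting in the next proof is in the spirit of Chung, Diaconis
and Graham \cite{CDG}.

\begin{lm}\label{lm:a}
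There is an integer $a$ with $q/8\le a<q/4$ and the following property.
If $k\in(-q/2,q/2]$ is an integer such that $E_q(k)$ and $E_a(k)$ are both
at most $\ell/4000$, then $|k|\le q^{1/3}$.
\end{lm}

\begin{proof}
Let $P$ be the set of integers $\sum_{i=0}^{\ell-1}c_i2^i$, where
$c_i\in\{0,\pm1,\pm2\}$ and at most $\ell/100$ of the $c_i$ are non-zero.
Give each string in $\{0,\pm1,\pm2\}^\ell$ with $j$ non-zero entries the
weight $2^{-7j}$. The total weight is $(33/32)^\ell$, and hence
\[
 |P|\le2^{7\ell/100}(33/32)^\ell\le q^{1/8}.
\]

Let $1\le a\le q$, let $k\in(-q/2,q/2]$, and suppose
$E_a(k)\le\ell/4000$. We show that
\begin{equation}\label{eq:near}
 |ak/q-p|\le1/2\quad\text{for some }p\in P.
\end{equation}
Write $a_jk/q=p_j+\theta_j$ with $p_j\in\Z$ and $\theta_j\in(-1/2,1/2]$.
Then $p_0=0$, and the integers
\[
 c_j=p_{j+1}-2p_j=2\theta_j-\theta_{j+1}+\delta_jk/q
\]
satisfy $|c_j|\le2$. If $c_j\ne0$, then
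$|2\theta_j-\theta_{j+1}|\ge1/2$, so that
$\theta_j^2+\theta_{j+1}^2\ge1/20$. Hence at most $40E_a(k)\le\ell/100$ of
the $c_j$ are non-zero. Since $h\le\ell$, we have
$p_h=\sum_{j<h}c_j2^{h-1-j}\in P$. This proves (\ref{eq:near}).

Now suppose that $a\in[q/8,q/4)$ fails the required property for some $k$.
Then $|k|>q^{1/3}$. Applying (\ref{eq:near}) with $q$ in place of $a$
gives $k\in P$. For a given pair $(k,p)\in P\times P$ with $|k|>q^{1/3}$,
at most $q^{2/3}+1$ integers $a$ satisfy $|ak/q-p|\le1/2$. So at most
$2q^{11/12}$ integers $a$ fail. This is less than $q/8$, since $\ell>48$.
\end{proof}

Fix $a$ as in Lemma~\ref{lm:a}. We compute $q$ and $a$ by repeated
addition. Start with a \emph{node} $u$ of value $\val(u)=1$. An
\emph{addition} takes two existing nodes $x,y$, possibly equal, and
creates a new node $z$ with $\val(z)=\val(x)+\val(y)$. By $\ell$ doublings
starting from $u$, create nodes of values $2,4,\dots,q$, and call the last
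one $u^*$. Starting again from $u$, create new nodes of values
$a_1,\dots,a_{\ell-3}$, each time doubling the previous one and then
adding $u$ if necessary. The number $r$ of additions is at most
$3\ell-6$.

We turn this computation into a set $X$ of points and a system of triples
on $X$. Every node is a point. For each addition, with nodes $x,y,z$ as
above, take two new points $x',y'$ and a new copy of the Fano plane. Choose
two distinct points $o,o'$ of this plane. The triples belonging to the
addition are the seven lines of the plane and
\[
 \{x,x',o\},\qquad\{y,y',o'\},\qquad\{x',y',z\}.
\]
Finally, add the triple $T_0=\{u^*,o_1,o_2\}$, where $o_1$ and $o_2$ lie in
two different Fano planes. There are $10r+1$ points and $10r+1$ triples,
and two distinct triples have at most one common point.

Put $\val(x')=-\val(x)$ and $\val(y')=-\val(y)$ for each addition, and give
the value $0$ to the points of the Fano planes. Then the values on $T_0$
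have sum $q$, and the values on every other triple have sum $0$.

\begin{df}
The vertices of the graph $\Gamma_\ell$ are the triples and one further
vertex $\omega$. Two distinct triples are adjacent if they meet, and
$\omega$ is adjacent only to $T_0$.
\end{df}

The graph $\Gamma_\ell$ is connected and has at most $30\ell$ vertices. Let
$A$ be its adjacency matrix. Let $e_x$ $(x\in X)$ be the standard basis of
$\R^X$, and let $K$ be the lattice generated by the vectors
$e_T=\sum_{x\in T}e_x$, where $T$ runs over the triples.

\begin{lm}\label{lm:K}
We have $6qe_u\in K$, and $6e_x-6\val(x)e_u\in K$ for every $x\in X$.
\end{lm}

\begin{proof}
If $o$ is a point of a Fano plane, then
$6e_o=3\sum_{T\ni o}e_T-\sum_Te_T$, where $T$ runs over the lines of that
plane. Thus $6e_o\in K$. The other three triples of an addition now give
\[
 6e_{x'}\equiv-6e_x,\quad 6e_{y'}\equiv-6e_y,\quad
 6e_z\equiv6e_x+6e_y\pmod K .
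\]
The second assertion follows by induction on the additions. The triple
$T_0$ gives $6e_{u^*}\in K$, and hence $6qe_u\in K$.
\end{proof}

\begin{lm}\label{lm:rep}
There is a vector $e_\omega\in\R^X\oplus\R$ with $(e_\omega,e_u)=1/q$ such
that $e_\omega$ and the vectors $e_T$ form a basis of $\R^X\oplus\R$ with
Gram matrix $A+3I$. Moreover, $-3<\lambda_{\min}(\Gamma_\ell)<-2$.
\end{lm}

\begin{proof}
Put $\mu=q^{-1}\sum_{x\in X}\val(x)e_x$. The node $u$ and the first $\ell$
additions contribute
\[
 q^{-2}+\frac32\sum_{j=1}^\ell4^{j-\ell}<2
\]
to $|\mu|^2$. For $1\le j\le\ell-3$, at most two additions lead from
$a_{j-1}$ to $a_j<2^{j+1}$, and each contributes at most $2a_j^2/q^2$.
Together these contribute less than
$4\sum_{j\le\ell-3}4^{j+1-\ell}\le1/3$. Hence $|\mu|^2<3$, and we put
\[
 e_\omega=\bigl(\mu,\sqrt{3-|\mu|^2}\,\bigr).
\]
Then $(e_\omega,e_T)$ is $1$ for $T=T_0$ and $0$ otherwise, so the Gram
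matrix is $A+3I$. By Lemma~\ref{lm:K} the vectors $e_T$ span $\R^X$, and
their number is $|X|$. So we have a basis, and $A+3I$ is positive
definite.

Take a Fano line through $o_1$, a Fano line through $o_2$, the triple other
than $T_0$ containing $u^*$, and $\omega$. These are pairwise non-adjacent
neighbours of $T_0$. Add a line of the plane of $o_1$ which misses $o_1$.
We obtain an induced tree properly containing $K_{1,4}$, and its smallest
eigenvalue is less than $-2$.
\end{proof}

\begin{prop}\label{prop:lower}
If $s$ is a positive integer and $\ell\ge144000s$, then $\Gamma_\ell$ is
not $s$-integrable.
\end{prop}

\begin{proof}
Suppose $s(A+3I)=N^TN$, where $N$ is an integer matrix with $m$ rows, none
of them zero. Taking traces gives $m\le90s\ell\le\ell^2$. Let
$\Psi:\R^X\oplus\R\to\R^m$ be the linear map which sends the basis of
Lemma~\ref{lm:rep} to the columns of $N$. It multiplies inner products by
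$s$, and it maps $K$ and $e_\omega$ into $\Z^m$. By Lemma~\ref{lm:K}, we
can write
\[
 6\Psi(e_u)_i=n_i+k_i/q\qquad(1\le i\le m)
\]
with integers $n_i$ and $k_i$, where $-q/2<k_i\le q/2$.

\begin{cl}\label{cl:small}
$|k_i|\le q^{1/3}$ for every $i$.
\end{cl}

Since $s^{-1}\Psi\Psi^T$ is an orthogonal projection, we have
$\sum_{x\in X}\Psi(e_x)_i^2\le s$. By Lemma~\ref{lm:K},
$6\Psi(e_x)_i\equiv\val(x)k_i/q\pmod1$. Therefore
\[
 \sum_{x\in X}\|\val(x)k_i/q\|^2\le36s\le\ell/4000 .
\]
Each of $E_q(k_i)$ and $E_a(k_i)$ is a subsum of the left-hand side. The
claim follows from Lemma~\ref{lm:a}.

\begin{cl}\label{cl:zero}
$k_i=0$ for every $i$.
\end{cl}

We have $\sum_i(qn_i+k_i)^2=|6q\Psi(e_u)|^2=36sq^2$, so $q$ divides
$\sum_ik_i^2$. On the other hand, $\sum_ik_i^2\le\ell^2q^{2/3}<q$ by
Claim~\ref{cl:small}. Hence $\sum_ik_i^2=0$.

\medskip
By Claim~\ref{cl:zero}, $6\Psi(e_u)\in\Z^m$. Then
$(6\Psi(e_u),\Psi(e_\omega))=6s/q$ is an integer. This contradicts
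$0<6s<q$.
\end{proof}

\section{SOME LEMMAS ON LATTICES}

For a lattice $L$, let $\R L$ be its real span, let $\det L$ be the
determinant of the Gram matrix of a basis, and let
\[
 L^*=\{y\in\R L\mid (x,y)\in\Z\text{ for all }x\in L\}.
\]
We have $\det L^*=1/\det L$. By Minkowski's theorem, a lattice $L$ of rank
$r\ge1$ has a non-zero vector of norm at most $r(\det L)^{1/r}$.

Let $b_1,\dots,b_r$ be an ordered basis of $L$. We write $\tilde b_k$ for
the component of $b_k$ orthogonal to $b_1,\dots,b_{k-1}$, and we call
$|\tilde b_k|^2$ the \emph{pivot} of $b_k$. It is the squared distance from
$b_k$ to the real span of its predecessors. The product of the pivots is
$\det L$. The first lemma is Babai's nearest plane rounding \cite{Babai}.

\begin{lm}\label{lm:round}
Let $R$ be a lattice with basis $r_1,\dots,r_p$ and pivots $d_1,\dots,d_p$.
Every coset of $R$ in $\R R$ contains a vector $e$ such that
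$|(e,\tilde r_j)|\le d_j/2$ for all $j$. Such a vector satisfies
$|e|^2\le\frac14\sum_jd_j$.
\end{lm}

\begin{proof}
For $j=p,p-1,\dots,1$, subtract an integer multiple of $r_j$ so that the
coefficient of $\tilde r_j$ lies in $[-1/2,1/2]$. This does not change the
coefficients of $\tilde r_{j+1},\dots,\tilde r_p$.
\end{proof}

The basis in the next lemma comes from Korkine--Zolotarev reduction of the
dual lattice. Estimates of this kind are well known (cf.\ \cite{LLS}); we
include the proof.

\begin{lm}\label{lm:flag}
Let $L$ be a lattice of rank $r\le n$, and let $\tau>0$. Suppose that, for
every non-zero sublattice $K$ of $L$, the lattice $K^*$ has a non-zero
vector of norm at most $1/\tau$. Then $L$ has a basis whose pivots
$M_1,\dots,M_r$ are at least $\tau$ and satisfy
\[
 M_i\le n^{2+\ln n}M_k\qquad(i<k).
\]
\end{lm}

\begin{proof}
Put $L_r=L$. For $k=r,\dots,1$, let $v_k$ be a shortest non-zero vector of
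$L_k^*$, and put $L_{k-1}=L_k\cap v_k^\perp$. Since $v_k$ is primitive in
$L_k^*$, there is $b_k\in L_k$ with $(b_k,v_k)=1$. Then $b_1,\dots,b_k$ is
a basis of $L_k$, and $\tilde b_k=v_k/|v_k|^2$. Hence
$M_k=1/|v_k|^2\ge\tau$.

Fix $i$. For $k\ge i$, put $j=k-i+1$, and let $\alpha_j$ be the mean of
$\ln M_i,\dots,\ln M_k$. The vectors of $L_k^*$ orthogonal to $L_{i-1}$
form the dual of the projection of $L_k$ to $L_{i-1}^\perp$. This lattice
has rank $j$ and determinant $(M_i\cdots M_k)^{-1}$. By Minkowski's theorem
and the choice of $v_k$,
\begin{equation}\label{eq:mink}
 \ln M_k\ge\alpha_j-\ln j .
\end{equation}
For $j\ge2$ we have $j\alpha_j=(j-1)\alpha_{j-1}+\ln M_k$, so
(\ref{eq:mink}) gives $\alpha_j\ge\alpha_{j-1}-(\ln n)/(j-1)$. Summing, we
obtain $\alpha_j\ge\ln M_i-(1+\ln n)\ln n$. Substituting this into
(\ref{eq:mink}) completes the proof.
\end{proof}

The orthogonal lattice of $(1,B,B^2,\dots)$ has a short basis, a fact much
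used in lattice cryptography (cf.\ \cite{MP}). We need a variant with a
prescribed norm.

\begin{lm}\label{lm:digits}
Let $B\ge2$, $D\ge1$ and $W$ be integers with $1\le W\le B^{2D}$. There are
$l\le5D$ and $w\in\Z^l$ such that $|w|^2=W$, some coordinate of $w$ is $1$,
and $\Z^l\cap w^\perp$ has a basis of vectors of norm at most $2B^2$.
\end{lm}

\begin{proof}
Write $W=\sum_{j=0}^{h-1}c_jB^{2j}$ with digits $1\le c_j\le B^2$. Then
$h\le D$. By Lagrange's theorem, $c_j=1+\sum_{i=1}^4c_{j,i}^2$ with integers
$c_{j,i}$. Let $f_{j,i}$ $(0\le j<h,\ 0\le i\le4)$ be the standard basis of
$\Z^{5h}$, and put
\[
 w=\sum_{j=0}^{h-1}B^j\Bigl(f_{j,0}+\sum_{i=1}^4c_{j,i}f_{j,i}\Bigr).
\]
Then $|w|^2=W$ and $(w,f_{0,0})=1$. The vectors $f_{j,i}-c_{j,i}f_{j,0}$
$(i\ge1)$ and $f_{j,0}-Bf_{j-1,0}$ $(j\ge1)$ are orthogonal to $w$ and have
norm at most $B^2+1$. Together with $f_{0,0}$ they form a basis of
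$\Z^{5h}$. Hence they form a basis of $\Z^{5h}\cap w^\perp$.
\end{proof}

\section{MAIN THEOREM: THE SCALE OF INTEGRABILITY}

All our upper bounds come from the following proposition. We embed a basis
one vector at a time. The point is to keep control of the lattice of
integer vectors orthogonal to those already chosen.

\begin{prop}\label{prop:embed}
Let $L$ be an integral lattice with basis $b_1,\dots,b_r$ and pivots
$M_1,\dots,M_r$. Let $B_k\ge2$ and $D_k\ge1$ be integers with
$M_k\le B_k^{2D_k}$, and put $m=5(D_1+\dots+D_r)$. If
\begin{equation}\label{eq:cond}
 M_k\ge2mB_i^2\qquad\text{whenever }i<k,
\end{equation}
then $L$ embeds in $\Z^m$.
\end{prop}

\setcounter{cl}{0}
\begin{proof}
For $k=0,1,\dots,r$, we construct an integer $m_k\le5(D_1+\dots+D_k)$ and
vectors $x_1,\dots,x_k\in\Z^{m_k}$ satisfying the following conditions:
\begin{enumerate}[(a)]
\item $(x_i,x_j)=(b_i,b_j)$ for all $i,j\le k$;
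\item the map $\Z^{m_k}\to\Z^k$, $y\mapsto((y,x_1),\dots,(y,x_k))$, is
surjective;
\item the kernel $R_k$ of this map has a basis in which every pivot $d$
satisfies
\[
 \frac1d\ge\frac{2m-k}{4mB_i^2}
\]
for some $i\le k$, which may depend on the pivot.
\end{enumerate}
For $k=0$, take $m_0=0$. Condition (a) for $k=r$ is the assertion.

Suppose that (a)--(c) hold for some $k<r$. Let $r_1,\dots,r_p$ be the basis
in (c), with pivots $d_1,\dots,d_p$. Since $k\le m$, each $d_j$ is at most
$4B_i^2$ for some $i\le k$. Hence $d_j\le2M_{k+1}/m$ by (\ref{eq:cond}).

By (b) and the integrality of $L$, there is $y\in\Z^{m_k}$ with
$(y,x_i)=(b_{k+1},b_i)$ for all $i\le k$. Write $y=v+e$, where $v$ lies in
the real span of $x_1,\dots,x_k$, and $e$ lies in its orthogonal complement
$\R R_k$. By (a), $v$ corresponds to the projection of $b_{k+1}$ to the
span of $b_1,\dots,b_k$. Thus $|v|^2=|b_{k+1}|^2-M_{k+1}$. We may add any
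vector of $R_k$ to $y$. So, by Lemma~\ref{lm:round} and $p\le m$, we may
assume that
\begin{equation}\label{eq:e}
 |(e,\tilde r_j)|\le d_j/2\quad(1\le j\le p),\qquad |e|^2\le M_{k+1}/2 .
\end{equation}
Then
\[
 W=|b_{k+1}|^2-|y|^2=M_{k+1}-|e|^2
\]
is an integer with $0<M_{k+1}/2\le W\le M_{k+1}$. Let $w\in\Z^l$ be given by
Lemma~\ref{lm:digits} for $W$, $B_{k+1}$ and $D_{k+1}$, and let $f\in\Z^l$ be
a standard basis vector with $(f,w)=1$. Put $m_{k+1}=m_k+l$, replace $x_i$
by $x_i\oplus0$ for $i\le k$, and put $x_{k+1}=y\oplus w$.

\begin{cl}
Conditions {\rm (a)} and {\rm (b)} hold for $k+1$.
\end{cl}

Condition (a) follows from the choice of $y$ and $W$. The vector $0\oplus f$
is mapped to $(0,\dots,0,1)$, so (b) for $k+1$ follows from (b) for $k$.

\begin{cl}
Condition {\rm (c)} holds for $k+1$.
\end{cl}

Since $(z,y)=(z,e)$ for $z\in R_k$, we have
\[
 R_{k+1}=\{z\oplus z'\mid z\in R_k,\ z'\in\Z^l,\ (z,e)+(z',w)=0\}.
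\]
The projection $R_{k+1}\to R_k$ has kernel $0\oplus(\Z^l\cap w^\perp)$, and
it maps
\[
 r_j'=r_j\oplus\bigl(-(r_j,e)f\bigr)\in R_{k+1}
\]
to $r_j$. So the basis of the kernel given by Lemma~\ref{lm:digits},
followed by $r_1',\dots,r_p'$, is a basis of $R_{k+1}$. The pivots in the
first group are at most $2B_{k+1}^2$, so they satisfy (c) with $i=k+1$.

To estimate the pivot $d_j'$ of $r_j'$, define a linear map on $\R R_k$ by
\[
 \Phi(z)=z\oplus\Bigl(-\frac{(z,e)}{W}\,w\Bigr).
\]
Since $f-w/W$ is orthogonal to $w$, each difference $r_j'-\Phi(r_j)$ lies in
the real span of the first group. Hence $r_j'$ is congruent to
$\Phi(\tilde r_j)$ modulo the real span of its predecessors. By
(\ref{eq:e}),
\[
 d_j'\le|\Phi(\tilde r_j)|^2=d_j+\frac{(\tilde r_j,e)^2}{W}
 \le d_j+\frac{d_j^2}{4W}.
\]
Let $i\le k$ be an index for which $d_j$ satisfies (c). By (\ref{eq:cond}),
$W\ge M_{k+1}/2\ge mB_i^2$. Therefore
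\[
 \frac1{d_j'}\ge\frac1{d_j}-\frac1{4W}\ge\frac{2m-k-1}{4mB_i^2}.
\]
This proves the claim and completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take $\Gamma_\ell$ with $\ell=144000s_0$, and apply
Lemma~\ref{lm:rep} and Proposition~\ref{prop:lower}.

For (ii), let $L$ be the lattice of the graph. It is integral, has rank
$r\le n$, and is generated by vectors of norm at most $t$. We may assume
$r\ge1$. We first note that
\begin{equation}\label{eq:s}
 s\ge20\,tn\log_2(4st).
\end{equation}
Indeed, for $s=200\,tn\log_2(2tn)$ we have $4st\le800(tn)^3\le(2tn)^{10}$,
and $s/\log_2(4st)$ increases with $s$.

Let $K$ be a non-zero sublattice of $L$. Some generator of $L$ is not
orthogonal to $K$. Its projection to $\R K$ is a non-zero vector of $K^*$ of
norm at most $t$. By Lemma~\ref{lm:flag}, $\sqrt s\,L$ has a basis with
pivots $M_k\ge s/t>1$. Hadamard's inequality, applied to $r$ linearly
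independent generators, gives $\det L\le t^r$. Hence
$M_1\cdots M_r\le(st)^r$.

Put $B_k=2$ and $D_k=\lceil\log_4M_k\rceil$. Then
\[
 m=5\sum_kD_k\le5n\bigl(1+\log_4(st)\bigr)=\tfrac52\,n\log_2(4st).
\]
By (\ref{eq:s}), $2mB_i^2=8m\le s/t\le M_k$. Thus $\sqrt s\,L$ embeds in
$\Z^m$ by Proposition~\ref{prop:embed}.
\end{proof}

For Theorem~\ref{thm:valency}, we attach fat vertices and replace them by
large cliques, as in \cite{Hoffman,WN}. For $s=1$ and norm $3$, the fat
vertices were recovered from an integral representation in \cite{KYY}. An
averaging argument does this in general.

\begin{proof}[Proof of Theorem~\ref{thm:valency}]
Let $\Gamma$ be the graph of Theorem~\ref{thm:main}(i), with adjacency matrix
$A$. For each vertex $v$, take $t-3$ new cliques of size $h$, and join all
their vertices to $v$. Write $Q\sim v$ if the clique $Q$ is attached to $v$.
The resulting graph $G$ is connected and has minimum valency at least $h$.
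We show that $G$ has the required properties if $h$ is large.

Take linearly independent vectors $b_v$ with Gram matrix $A+3I$. Take further
orthonormal vectors, orthogonal to all $b_v$: one vector $f_Q$ for each new
clique $Q$, and one vector $f_y$ for each new vertex $y$. The vectors
\[
 b_v+\sum_{Q\sim v}f_Q,\qquad f_Q+\sqrt{t-1}\,f_y\quad(y\in Q)
\]
are linearly independent and have Gram matrix $A(G)+tI$. Hence
$\lambda_{\min}(G)>-t$. Next, extend an eigenvector $x$ for
$\lambda_{\min}(\Gamma)$ by the value $-x_v/h$ on each clique $Q\sim v$. As
$h\to\infty$, its Rayleigh quotient tends to
$\lambda_{\min}(\Gamma)-(t-3)<-t+1$. So $\lambda_{\min}(G)<-t+1$ for large
$h$.

Suppose that $s(A(G)+tI)=N^TN$ for some $s\le s_0$ and some integer matrix
$N$, with columns $N_y$. Let $z_Q$ be the mean of the columns $N_y$
$(y\in Q)$. The vectors $N_y-z_Q$ $(y\in Q)$ have Gram matrix
$s(t-1)(I-J/h)$, where $J$ is the all-ones matrix. Its largest eigenvalue is
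at most $st$, so $\sum_{y\in Q}(N_y-z_Q)_i^2\le st$ for each coordinate $i$.
Hence each coordinate of $z_Q$ is within $\sqrt{st/h}$ of an integer.

Let $c_Q$ be an integer vector nearest to $z_Q$. Each $N_y$ is an integer
vector of norm $st$, so
$\sum_i|(z_Q-c_Q)_i|\le\sum_i|(z_Q)_i|\le st$. Therefore
\begin{equation}\label{eq:core}
 |z_Q-c_Q|^2\le st\sqrt{st/h}.
\end{equation}
We have $|z_Q|^2=s+s(t-1)/h$, and $(z_Q,z_{Q'})=0$ for $Q\ne Q'$. For a vertex
$v$ of $\Gamma$, the product $(z_Q,N_v)$ is $s$ if $Q\sim v$, and $0$
otherwise. Inner products of integer vectors are integers. So, if $h$ is
large in terms of $s_0$ and $t$, then (\ref{eq:core}) forces
\[
 |c_Q|^2=s,\qquad(c_Q,c_{Q'})=0,\qquad(c_Q,N_v)=(z_Q,N_v).
\]
The integer vectors $N_v-\sum_{Q\sim v}c_Q$ then have Gram matrix $s(A+3I)$.
This contradicts the choice of $\Gamma$.
\end{proof}

For a general lattice the determinant is not bounded in terms of the rank, so
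we let the bases $B_k$ vary. For $n\ge2$, put
\[
 D(n)=\lceil(2+\ln n)\log_2n\rceil,\qquad \tau(n)=3000\,nD(n).
\]

\begin{prop}\label{prop:criterion}
Let $L$ be an integral lattice of rank at most $n$. Suppose that, for every
non-zero sublattice $K$ of $L$, the lattice $K^*$ has a non-zero vector of
norm at most $1/\tau(n)$. Then $L$ embeds in $\Z^{5nD(n)}$.
\end{prop}

\begin{proof}
Write $D=D(n)$. Then $D\ge3$ and $2^D\ge n^{2+\ln n}$. By
Lemma~\ref{lm:flag}, $L$ has a basis with pivots $M_k\ge\tau(n)$ such that
$M_i\le2^DM_k$ for $i<k$. Put $D_k=D$ and $B_k=\lceil M_k^{1/(2D)}\rceil\ge2$.
The number $m$ in Proposition~\ref{prop:embed} is at most $5nD$. For $i<k$, we
have $B_i^2\le4M_i^{1/D}\le8M_k^{1/D}$. So (\ref{eq:cond}) holds if
$M_k^{1-1/D}\ge80nD$, that is, if
\[
 M_k\ge80nD\,(80nD)^{1/(D-1)}.
\]
Both $n$ and $D$ are at most $2^{D-1}$, so
$(80nD)^{1/(D-1)}\le4\sqrt{80}<36$. Since $80\cdot36<3000$, the condition is
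satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Write $\tau=\tau(n)$. We prove both parts with the bound
$n\tau=O(n^2\log^2n)$.

(i) Let $L$ be integral of rank at most $n$, and let $K$ be a non-zero
sublattice. Then $\det K\ge1$, so $K^*$ has a non-zero vector of norm at most
$n$ by Minkowski's theorem. Hence $(\sqrt s\,K)^*$ has a non-zero vector of
norm at most $n/s$. If $s\ge n\tau$, then Proposition~\ref{prop:criterion}
applies to $\sqrt s\,L$.

(ii) A list of $p$ integral linear forms in $n$ variables is a homomorphism
$\Z^n\to\Z^p$, and its image has rank at most $n$. So it suffices to show that
every sublattice $L$ of any $\Z^p$, of rank $r\le n$, embeds in $\Z^{r\tau}$.
We use induction on $r$, the case $r=0$ being trivial. For a sublattice $K$ of
$L$, let $S(K)$ be the set of coordinates which do not vanish identically on
$K$.

First suppose that some sublattice $K$ of rank $j\ge1$ satisfies
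$|S(K)|\le j\tau$. Let $L'$ be the projection of $L$ to the coordinates outside
$S(K)$. This projection is zero on $K$, so $L'$ has rank at most $r-j$. By
induction, $L'$ embeds in $\Z^{(r-j)\tau}$. Since
$L\subset\Z^{S(K)}\oplus L'$, the lattice $L$ embeds in $\Z^{r\tau}$.

Next suppose that every sublattice $K$ of rank $j\ge1$ satisfies
$|S(K)|>j\tau$. The projections of the standard basis vectors of $\Z^p$ to
$\R K$ lie in $K^*$, and their norms have sum $j$. Exactly $|S(K)|$ of them are
non-zero, so one of these has norm less than $1/\tau$. By
Proposition~\ref{prop:criterion}, $L$ embeds in $\Z^{5nD(n)}$, and
$5nD(n)\le r\tau$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Babai} L.~Babai, On Lov\'asz' lattice reduction and the nearest
lattice point problem, Combinatorica 6 (1986), 1--13.

\bibitem{BCIL} C.~N.~Beli, W.~K.~Chan, M.~I.~Icaza and J.~Liu, On a Waring's
problem for integral quadratic and Hermitian forms, Trans. Amer. Math. Soc.
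371 (2019), 5505--5527.

\bibitem{CGSS} P.~J.~Cameron, J.~M.~Goethals, J.~J.~Seidel and E.~E.~Shult,
Line graphs, root systems, and elliptic geometry, J. Algebra 43 (1976),
305--327.

\bibitem{CKLY} M.-Y.~Cao, J.~H.~Koolen, J.-Y.~Liu and Q.~Yang, Signed graphs
with fixed smallest eigenvalue at least $-3$ and their lattices,
arXiv:2607.02951.

\bibitem{CDG} F.~R.~K.~Chung, P.~Diaconis and R.~L.~Graham, Random walks
arising in random number generation, Ann. Probab. 15 (1987), 1148--1165.

\bibitem{CS} J.~H.~Conway and N.~J.~A.~Sloane, Low-dimensional lattices V.
Integral coordinates for integral lattices, Proc. Roy. Soc. London Ser. A 426
(1989), 211--232.

\bibitem{Hoffman} A.~J.~Hoffman, On graphs whose least eigenvalue exceeds
$-1-\sqrt2$, Linear Algebra Appl. 16 (1977), 153--165.

\bibitem{Icaza} M.~I.~Icaza, Sums of squares of integral linear forms, Acta
Arith. 74 (1996), 231--240.

\bibitem{JKMT} H.~J.~Jang, J.~Koolen, A.~Munemasa and T.~Taniguchi, On fat
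Hoffman graphs with smallest eigenvalue at least $-3$, Ars Math. Contemp. 7
(2014), 105--121.

\bibitem{KO} M.-H.~Kim and B.-K.~Oh, Representations of integral quadratic
forms by sums of squares, Math. Z. 250 (2005), 427--442.

\bibitem{Ko} C.~Ko, On the representation of a quadratic form as a sum of
squares of linear forms, Quart. J. Math. Oxford 8 (1937), 81--98.

\bibitem{KCY} J.~H.~Koolen, M.-Y.~Cao and Q.~Yang, Recent progress on graphs
with fixed smallest eigenvalue, arXiv:2011.11935.

\bibitem{KRY} J.~H.~Koolen, M.~U.~Rehman and Q.~Yang, On the integrability of
strongly regular graphs, Graphs Combin. 35 (2019), 1273--1291.

\bibitem{KYY} J.~H.~Koolen, J.~Y.~Yang and Q.~Yang, On graphs with smallest
eigenvalue at least $-3$ and their lattices, Adv. Math. 338 (2018), 847--864.

\bibitem{LLS} J.~C.~Lagarias, H.~W.~Lenstra, Jr. and C.~P.~Schnorr,
Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal
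lattice, Combinatorica 10 (1990), 333--348.

\bibitem{MP} D.~Micciancio and C.~Peikert, Trapdoors for lattices: simpler,
tighter, faster, smaller, EUROCRYPT 2012, Lecture Notes in Comput. Sci. 7237,
Springer, 2012, 700--718.

\bibitem{Mordell} L.~J.~Mordell, A new Waring's problem with squares of linear
forms, Quart. J. Math. Oxford 1 (1930), 276--288.

\bibitem{T2} T.~Taniguchi, On graphs with the smallest eigenvalue at least
$-1-\sqrt2$, part II, arXiv:1110.1240.

\bibitem{WN} R.~Woo and A.~Neumaier, On graphs whose smallest eigenvalue is at
least $-1-\sqrt2$, Linear Algebra Appl. 226--228 (1995), 577--591.

\end{thebibliography}
\end{document}
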